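\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\bproof}{\paragraph{\bf Proof.}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\HH}{\mathbf H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{General type and hyperbolicity of almost all Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that only finitely many quotients of a given bounded symmetric domain by irreducible congruence lattices fail to be of general type. With finitely many exceptions their compactifications also satisfy the Green--Griffiths--Lang conjecture, and outside a proper subvariety the area of a curve is bounded linearly in its genus, with a constant that depends only on the domain. The lattices may have both torsion and cusps.
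\end{abstract}

\section{Introduction.}

Let $D$ be a bounded symmetric domain and $\Gamma\subset\Aut(D)$ an irreducible arithmetic lattice. The quotient $X=\Gamma\backslash D$ is Zariski open in a projective variety $X^*$, its Baily--Borel compactification. When $\Gamma$ is a congruence lattice, $X$ is called a (connected) {\it Shimura variety}. A variety is of {\it general type} if the canonical bundle of a smooth projective model is big. Cusps and fixed points can prevent this, and many classical Shimura varieties are rational. Our first question goes back, in dimension one, to Rademacher.

\begin{question}\label{q1}
Are all but finitely many Shimura varieties of a given dimension of general type?
\end{question}

For curves the answer is yes, by Thompson \cite{Th} and Long, Maclachlan and Reid \cite{LMR}. In higher dimensions the question has been studied one family at a time. Hilbert modular varieties were treated by Hirzebruch and Zagier \cite{HZ} and Tsuyumine \cite{Ts}, Siegel modular varieties by Tai \cite{Ta}, and moduli of K3 surfaces by Gritsenko, Hulek and Sankaran \cite{GHS}. Ma \cite{Ma} proved finiteness for the orthogonal groups of integral lattices of signature $(2,n)$ with $n\ge21$ or $n=17$, and for stable orthogonal groups with $n\ge9$. For ball quotients there are results of Bakker and Tsimerman \cite{BT} in the torsion-free case, and of Horinaga, Maeda and Yamauchi \cite{HMY} for certain unitary groups in even dimensions above twelve.

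Theorem~\ref{main} gives a positive answer to Question~\ref{q1} in every dimension. The field of definition, the commensurability class and the level all vary freely.

The conjectures of Green--Griffiths and Lang predict that a projective variety of general type has a proper closed subset containing all entire curves and all subvarieties that are not of general type. This leads to a second question.

\begin{question}\label{q2}
Do these conjectures hold for all but finitely many of the compactifications $X^*$ of a given dimension?
\end{question}

They are known when $\Gamma$ is a sufficiently deep principal congruence subgroup of a fixed lattice, by Nadel \cite{Na} and Brunebarbe \cite{Br1}, \cite{Br2}. Those covers have no elliptic points and are highly ramified along the whole boundary. Rousseau and Touzet \cite{RT} proved the statement on entire curves for all but finitely many Hilbert modular varieties. See also \cite{CDG}, \cite{Li} and \cite{Me}. Theorem~\ref{main} answers Question~\ref{q2} positively as well.

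Our area bound for curves is modeled on an argument of Hass, Rubinstein and Wang \cite{HRW}. By Gauss--Bonnet, a minimal surface of genus $g$ with $k$ punctures in a hyperbolic 3-manifold has area at most $2\pi(2g-2+k)$. They observe that if each puncture accounts for more area than it adds to this bound, then $k$ drops out, leaving an estimate in terms of $g$ that is independent of the manifold. Complex curves in $X$ are minimal surfaces, with punctures and cone points. We make the same comparison for them. We apply a local curvature inequality to entire curves and to subvarieties of any dimension.

In \cite{HRW} the area due to a puncture is found in an embedded cusp. Here it is measured by an automorphic form whose vanishing at the cusps and fixed points is large compared with its weight. Such forms are a standard tool \cite{Mu}, \cite{Ta}, \cite{Na}. What is new is that they exist as soon as most of $X$ has large injectivity radius.

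To state the results we define the {\it thin part}
$$X_{<R}=\{\Gamma z:\ d(z,\gamma z)<R\mbox{ for some }\gamma\in\Gamma,\ \gamma\ne1\}.$$
For a fixed domain $D$ we prove the following.

\begin{enumerate}
\item There are constants $R$ and $\delta>0$ such that if $\vol X_{<R}\le\delta\vol X$, then $X^*$ is of general type and satisfies the conjectures above. Outside a proper subvariety, a curve of genus $g$ has area at most a constant times $g-1$ (Theorem~\ref{thick}).

\item This applies to all but finitely many conjugacy classes of irreducible congruence lattices. For each $g$, the curves of genus at most $g$ are Zariski dense in only finitely many of the quotients. If $D$ is irreducible of rank at least two, the word ``congruence'' can be omitted (Theorem~\ref{main}).

\item Ma's finiteness theorem extends to all $n\ge3$, and the moduli spaces of polarized K3 surfaces of large degree satisfy the Green--Griffiths--Lang conjecture (Corollary~\ref{orth}).
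\end{enumerate}

There are only finitely many domains $D$ of each dimension, so the second statement settles both questions. The proof does not produce a list of the exceptions.

Section 2 collects background. In Section 3 we construct the automorphic form. The area comparison is made in Section 4, and the finiteness theorem is proved in Section 5.

Varieties are irreducible and defined over $\C$, the genus of a curve is its geometric genus, and $dd^c=i\partial\bar\partial$.

\section{Preliminaries.}

We take $D\subset\C^n$ in its Harish-Chandra realization, so it is convex and invariant under $z\mapsto e^{i\theta}z$. Put $G=\Aut(D)$, and let $j(g,z)$ be the Jacobian determinant of $g\in G$. Let $B(z,\zeta)$ be the Bergman kernel and $B(z)=B(z,z)$. The form $\omega=dd^c\log B(z)$ is an invariant K\"ahler form of non-positive sectional curvature. We scale distances so that $\omega$ is the area form on complex curves. If $d\lambda$ is Lebesgue measure, then $dv=B(z)\,d\lambda$ is invariant, and hence is a constant multiple of $\omega^n$.

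\begin{lemma}\label{curv}
There is $\kappa>0$, depending only on $D$, with the following property. If $W\subset D$ is a complex submanifold of dimension $p\ge1$, and $\omega^p|_W=a\,d\lambda$ in local coordinates on $W$, then $dd^c\log a\ge\kappa\,\omega|_W$.
\end{lemma}

\bproof The bisectional curvature of $D$ is non-positive, and its holomorphic sectional curvature has a negative upper bound. Both bounds pass to $W$. The Ricci curvature of $W$ at a unit vector is a sum of bisectional curvatures, one of which is the holomorphic sectional curvature of that vector. The Ricci form is $-dd^c\log a$. \qed

An {\it automorphic form} of weight $m$ is a holomorphic function $f$ on $D$ with $f(\gamma z)j(\gamma,z)^m=f(z)$ for $\gamma\in\Gamma$. Its norm $\|f\|=|f|B^{-m/2}$ is a function on $X$, and
\begin{equation}\label{PL}
dd^c\log\|f\|^2=-m\omega\qquad\mbox{where }f\ne0.
\end{equation}
If $n=1$ we also require $f$ to be holomorphic at the cusps. This is automatic when $\|f\|$ is bounded.

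\begin{lemma}\label{BB}
Let $\Gamma$ be an irreducible arithmetic lattice. The forms of each weight make up a finite-dimensional space, and $X^*$ is normal. There are an ample $\Q$-divisor class $L$ on $X^*$ and an integer $r\ge1$ such that:
\begin{enumerate}
\item $rL$ is Cartier, and if $r$ divides $m$ the sections of $mL$ are the forms of weight $m$;
\item $(2\pi)^nL^n=\int_X\omega^n$;
\item if $e$ generates ${\cal O}(rL)$ at a point of $X^*$, then $\|e\|$ has a positive lower bound on the part of $X$ near that point.
\end{enumerate}
\end{lemma}

\bproof Everything up to (1) is due to Baily and Borel \cite{BB}. For neat lattices (2) is proved by Mumford \cite{Mu}. The general case follows, since on passing to a subgroup of finite index both sides are multiplied by the index.

For (3), suppose that $n\ge2$. Then $X^*-X$ has codimension at least two \cite{BB}. The function $-\log\|e\|$ is plurisubharmonic on $X$ by (\ref{PL}). On a normal variety such a function extends across a set of codimension two, so it is locally bounded above. If $n=1$, then $\|e\|$ grows like a positive power of the height in a cusp. \qed

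Next we recall the arithmetic terminology. The identity component $G^0$ is a product $G_1\times\dots\times G_l$ of non-compact adjoint simple groups, whose Lie algebras $\g_j$ are absolutely simple. The adjoint representation embeds $G$ in $\Aut(\g)$, where $\g=\bigoplus\g_j$, and Zariski closures of subgroups of $G$ are taken there. For a subgroup $H\subset G$ we write $H^+=H\cap G^0$.

An irreducible arithmetic lattice $\Gamma$ comes from an absolutely simple adjoint group over a totally real field $k$. Let $\HH$ be its restriction of scalars to $\Q$. The identity component of $\HH(\R)$ is the product of $G^0$ and a compact group, and projection identifies an arithmetic subgroup of $\HH(\Q)$ with $\Gamma^+$. Let $\tilde\HH$ be the simply connected cover of $\HH$. We call $\Gamma$ a {\it congruence lattice} if the preimage of $\Gamma^+$ in $\tilde\HH(\Q)$ is open in the topology induced from the finite adelic group $\tilde\HH(\mathbb A_f)$. This includes the congruence subgroups of every group isogenous to $\HH$, and all maximal arithmetic lattices.

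\section{Counting automorphic forms.}

In this section $\Gamma$ is an irreducible arithmetic lattice. Let $V$ be the space of forms of weight two with bounded norm. Give it the inner product $\int_Xf\bar f'B^{-2}dv$, and choose an orthonormal basis $f_0,\dots,f_N$. The first lemma is classical, and has long been used to study towers of coverings; see for instance \cite{Rh}.

\begin{lemma}\label{kernel}
There is $c>0$, depending only on $D$, such that
$$c\sum_if_i(z)\overline{f_i(\zeta)}=P(z,\zeta):=\sum_{\gamma\in\Gamma}B(\gamma z,\zeta)^2j(\gamma,z)^2 .$$
If every non-trivial element of $\Gamma$ moves $0$ a distance at least $R\ge4$, then $|P(z,\zeta)-B(z,\zeta)^2|\le\epsilon(R)$ for $z,\zeta$ within distance one of $0$. Here $\epsilon(R)$ does not depend on $\Gamma$, and tends to zero as $R\to\infty$.
\end{lemma}

\bproof Put $b(z,\zeta)=|B(z,\zeta)|^2/B(z)B(\zeta)$. This function is invariant under the diagonal action of $G$, and $\int_Db(z,\cdot)\,dv=1$. The mean value inequality and homogeneity give
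$$b(z,\zeta)\le C\int_{d(\zeta,\cdot)<1}b(z,\cdot)\,dv,$$
with $C$ depending only on $D$. The term of $P$ indexed by $\gamma$ has absolute value $b(z,\gamma^{-1}\zeta)B(z)B(\zeta)$. The unit balls around the points $\gamma^{-1}\zeta$ have bounded overlap, locally uniformly in $\zeta$. So the series converges locally uniformly, and $P(\cdot,\zeta)\in V$. Under the hypothesis on $R$ these balls are disjoint, and
$$\sum_{\gamma\ne1}b(z,\gamma^{-1}\zeta)\le C\int_{d(0,\cdot)\ge R-3}b(0,\cdot)\,dv .$$
This proves the second statement.

For $f\in V$, unfolding gives the absolutely convergent integral
$$\langle f,P(\cdot,\zeta)\rangle=\int_Df(z)\overline{B(z,\zeta)}^{\,2}B(z)^{-2}\,dv(z).$$
When $\zeta=0$ the function $B(z,0)$ is constant, and averaging over the circle action shows that the integral is $cf(0)$, with $c=\int_Db(0,\cdot)^2dv$. This holds for any holomorphic $f$ with $|f|/B$ bounded, so by homogeneity the integral is $cf(\zeta)$ for every $\zeta$. Thus $P/c$ is the reproducing kernel of $V$. \qed

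For a set $I$ of $n+1$ indices, let $J_I$ be the determinant with columns $(f_i,\partial_1f_i,\dots,\partial_nf_i)$, $i\in I$. Such determinants are familiar from the study of rings of modular forms \cite{AI}. If $I=\{0,\dots,n\}$, then $J_I$ is $f_0^{n+1}$ times the Jacobian of the functions $f_i/f_0$. Hence each $J_I$ transforms with weight
$$q=2n+3 .$$
It is important that $q$ does not depend on $\Gamma$. Define a function on $X$ by
$$\rho=\sum_I\|J_I\|^2 .$$

\begin{lemma}\label{flat}
Given $\delta>0$ there is $R$, depending only on $D$ and $\delta$, such that $\rho>0$ and $dd^c\log\rho\ge-\delta\omega$ at all points outside $X_{<R}$.
\end{lemma}

\bproof After conjugating $\Gamma$ we may assume that the point is the image of $0$. By Lemma~\ref{kernel} and the Cauchy--Binet formula,
$$\rho=c^{-n-1}B^{-q}\det\begin{pmatrix}P&\bar\partial_\beta P\\ \partial_\alpha P&\partial_\alpha\bar\partial_\beta P\end{pmatrix},\qquad P=P(z,z).$$
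If $P$ is replaced by $B^2$, the determinant becomes $2^nB^{2n+2}\det(\partial_\alpha\bar\partial_\beta\log B)$, which is a positive constant times $B^q$. Now $P(z,\zeta)$ is holomorphic in $(z,\bar\zeta)$, so the convergence in Lemma~\ref{kernel} holds for all derivatives near the origin. Therefore, as $R\to\infty$, the function $\rho$ tends to a positive constant in the $C^2$ norm near $0$, uniformly in $\Gamma$. \qed

Suppose now that $\rho$ is not identically zero. Let $\Phi=[f_0:\dots:f_N]$, a rational map from $X^*$ to $\mathbb P^N$, and let $\omega_{FS}=dd^c\log\sum|x_i|^2$ be the Fubini--Study form. The next lemma says that $\rho$ vanishes fast enough to cancel every singularity of $\omega$, at cusps and fixed points alike.

\begin{lemma}\label{cancel}
The function $\rho$ is bounded. There is a constant $C$, depending on $\Gamma$, such that $\rho\,\omega\le C\,\Phi^*\omega_{FS}$ at all points of $D$ where $\rho>0$.
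\end{lemma}

\bproof To compute at the point $g(0)$, replace the vector $f=(f_0,\dots,f_N)$ by $(f\circ g)\,j(g,\cdot)^2$ and compute at $0$. The norms $\|f_i\|$ are bounded. So by Cauchy's estimates the new vector and its first derivatives are bounded at $0$, independently of $g$.

Let $\xi$ be a unit tangent vector at $0$, and choose linear coordinates, orthonormal at $0$, with $\partial_1=\xi$. Up to a fixed factor, $\rho$ equals $|f\wedge\partial_1f\wedge\dots\wedge\partial_nf|^2$. Hence it is bounded, and
$$\rho\le C_1|f\wedge\partial_1f|^2\le C_2\,\frac{|f\wedge\partial_1f|^2}{|f|^4}.$$
The last quotient is, up to a fixed factor, the squared Fubini--Study length of $d\Phi(\xi)$. \qed

The weight $q$ is too large for the $J_I$ themselves to be of use. We lower the ratio of weight to vanishing by a dimension count.

\begin{lemma}\label{count}
Let $Y$ be a smooth projective variety of dimension $n$. Let $A$ and $F$ be $\Q$-divisors, with $F$ effective and with $A$ and $A-F$ semiample. Suppose that $t$ is a positive integer and
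$$t^n\big(A^n-(A-F)^n\big)<A^n .$$
Then $m(A-tF)$ has a non-zero section for all sufficiently large and divisible $m$.
\end{lemma}

\bproof Choose a section $\sigma$ of $(t-1)mA$ that does not vanish identically on any component of $F$. Multiplication by $\sigma$ preserves orders of vanishing along these components. So it induces an injection
$$H^0(mA)/H^0(mA-tmF)\longrightarrow H^0(tmA)/H^0(tmA-tmF).$$
By asymptotic Riemann--Roch, the target has dimension
$$t^n\big(A^n-(A-F)^n\big)m^n/n!+o(m^n),$$
while $H^0(mA)$ has dimension $A^nm^n/n!+o(m^n)$. \qed

\begin{theorem}\label{weight}
For each positive integer $t$ there are $R$ and $\delta>0$, depending only on $D$ and $t$, such that the following holds whenever $\vol X_{<R}\le\delta\vol X$. There are a resolution $\mu:Y\to X^*$ on which $\Phi$ is a morphism, a proper closed subset $Z\subset X^*$, and a smooth function $u\le0$ on $U=X^*-Z$, such that:
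\begin{enumerate}
\item $U\subset X$, the group $\Gamma$ acts freely over $U$, and $\mu$ is an isomorphism over $U$;
\item $dd^cu=-(q/t)\,\omega$ and $e^u\omega\le\Phi^*\omega_{FS}$ on $U$.
\end{enumerate}
\end{theorem}

\bproof Choose $\delta<1/((n+1)t^n)$, and take $R$ from Lemma~\ref{flat}. Then $\rho$ is not identically zero. The products $J_{I_1}\cdots J_{I_r}$ have bounded norm, so they are sections of $rqL$. The sum of their squared norms is $\rho^r$.

Choose a projective resolution $\mu:Y\to X^*$ on which $\Phi$ is a morphism, and on which the linear system spanned by these products is the sum of a free system and a fixed divisor. Write the fixed divisor as $rqF$, and put $A=\mu^*L$. Both $A$ and $A-F$ are semiample. Pulling back the Fubini--Study form by the free system, we see that $2\pi(A-F)$ is represented by a smooth semipositive form $\theta$ on $Y$. On a dense Zariski open set,
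$$\theta=\omega+q^{-1}dd^c\log\rho .$$
By Lemma~\ref{flat} we have $\theta\ge(1-\delta)\omega$ outside $X_{<R}$. We discard the thin part and use Lemma~\ref{BB}(2) to get
$$(A-F)^n=(2\pi)^{-n}\int_Y\theta^n\ge(1-\delta)^{n+1}A^n\ge\big(1-(n+1)\delta\big)A^n .$$
So Lemma~\ref{count} applies. Since $X^*$ is normal, it yields a non-zero automorphic form $s$, of some weight $m$, whose pullback to $Y$ vanishes on $tmF$.

Fix $y\in Y$. Let $e$ generate ${\cal O}(rL)$ at $\mu(y)$, and let $h$ be a local equation for $rqF$ at $y$. Put $\alpha=\|e\|^{1/r}$ and $\beta=|h|^{1/rq}$. Near $y$ the ratio of $\rho^{1/2q}$ to $\alpha\beta$ lies between two positive constants, and $\|s\|^{1/m}\le C\alpha\beta^t$. By Lemma~\ref{BB}(3), $\alpha$ is bounded below. Therefore
$$\|s\|^{1/m}\le C'\rho^{t/2q}$$
near $y$. As $Y$ is compact, this holds everywhere with a single constant.

Choose $Z$ so that (1) holds and $s$ has no zeros in $U$. Put $u=(q/tm)\log\|s\|^2-M$, for a constant $M$. The equation in (2) follows from (\ref{PL}). Also $e^{u+M}$ is at most a constant times $\rho$. By Lemma~\ref{cancel}, both $u\le0$ and $e^u\omega\le\Phi^*\omega_{FS}$ hold when $M$ is large. \qed

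\section{Hyperbolicity for thick quotients.}

We now compare the area of a curve with the contribution of its punctures.

\begin{theorem}\label{thick}
There are $R$ and $\delta>0$, depending only on $D$, with the following property. If $\Gamma$ is an irreducible arithmetic lattice and $\vol X_{<R}\le\delta\vol X$, then there is a proper closed subset $Z\subset X^*$ such that:
\begin{enumerate}
\item every curve $C\subset X^*$ of genus $g$, not contained in $Z$, satisfies
$$\Area(C)\le 8\pi(g-1)/\kappa;$$
\item every non-constant holomorphic map $\C\to X^*$ has image in $Z$;
\item every subvariety of $X^*$ not contained in $Z$ is of general type. In particular $X$ is of general type.
\end{enumerate}
\end{theorem}

\bproof Fix $t$ so that $\eta=q/t$ is at most $\kappa/2n$, and apply Theorem~\ref{weight}.

Let $\varphi:S\to X^*$ be a non-constant holomorphic map from a connected Riemann surface, with image not contained in $Z$. It lifts to $Y$. The set $\varphi^{-1}(Z)$ is discrete, and we call its points punctures. Away from them write $\sigma=\varphi^*\omega=a\,d\lambda$ in a local coordinate, and write $u$ for $u\circ\varphi$. Lemma~\ref{curv} gives $dd^c\log a\ge\kappa\sigma$ there, in the sense of currents, since critical points of $\varphi$ only add positive point masses. Thus
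\begin{equation}\label{local}
dd^c(u+\log a)\ge(\kappa-\eta)\sigma .
\end{equation}
The form $\Phi^*\omega_{FS}$ is smooth on $Y$. So by Theorem~\ref{weight}(2) the subharmonic function $u+\log a$ is bounded above near each puncture. It therefore extends subharmonically. It follows that $\sigma$ has locally finite mass and that (\ref{local}) holds on all of $S$.

(1) Let $S$ be the normalization of $C$. Near a puncture, add to $u$ a subharmonic potential of $\eta\sigma$. The sum is harmonic off the puncture and bounded above. Hence $dd^cu=-\eta\sigma+2\pi\sum_p\nu_p[p]$ on $S$, where $[p]$ is the unit mass at the puncture $p$ and $\nu_p\ge0$. Integrating gives
\begin{equation}\label{pay}
2\pi\sum_p\nu_p=\eta\Area(C).
\end{equation}
By (\ref{local}) we have $dd^c\log a\ge\kappa\sigma-2\pi\sum_p\nu_p[p]$. In other words the angle defect of $\sigma$ at $p$ is at most $2\pi\nu_p$. By Gauss--Bonnet the total mass of $dd^c\log a$ is $2\pi(2g-2)$, so
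\begin{equation}\label{GB}
\kappa\Area(C)\le2\pi\Big(2g-2+\sum_p\nu_p\Big).
\end{equation}
These are the counterparts of the two area estimates of \cite{HRW}. Since $\eta\le\kappa/2$, the punctures can be eliminated between them, and we get $(\kappa/2)\Area(C)\le2\pi(2g-2)$.

(2) Let $S=\C$. Since $u\le0$, (\ref{local}) gives $dd^c\log(e^ua)\ge(\kappa/2)e^u\sigma$. We apply the Ahlfors--Schwarz lemma, in its form for metrics with subharmonic logarithm \cite{De}. On every disc, $e^u\sigma$ is at most a fixed multiple of the Poincar\'e metric of that disc. Letting the radius grow, we find $e^u\sigma=0$. So $\varphi$ is constant, a contradiction.

(3) Let $W\not\subset Z$ have dimension $p\ge1$, and let $\tilde W$ be a projective resolution of its strict transform in $Y$. On a dense Zariski open set $W_0\subset\tilde W$ the map to $X^*$ is an embedding into $U$. In a coordinate chart of $\tilde W$, write $\omega^p=a\,d\lambda$ on $W_0$. Then
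$$dd^c(pu+\log a)\ge(\kappa-p\eta)\,\omega\ge(\kappa/2)\,\omega\qquad\mbox{on }W_0 .$$
Also $e^{pu}\omega^p\le(\Phi^*\omega_{FS})^p$, so $pu+\log a$ is locally bounded above on the whole chart and extends to a plurisubharmonic function. These functions are the local weights of a singular metric on the canonical bundle of $\tilde W$. Its curvature current $T$ is positive, and is smooth and strictly positive on $W_0$. By a theorem of Boucksom \cite{Bo}, a line bundle on a projective manifold of dimension $p$ is big if it has a positive curvature current whose absolutely continuous part satisfies $\int T_{ac}^p>0$. So $W$ is of general type. \qed

{\bf Remark.} The passage from a function like $u$ to (2) and (3) follows a known pattern; compare \cite{Na}, \cite{RT}, \cite{Br2} and \cite{CDG}.

\medskip
A lower bound for area now controls curves of any fixed genus.

\begin{theorem}\label{genus}
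For each $g$ there is $R_g$, depending only on $D$ and $g$, with the following property. If $\Gamma$ is as in Theorem~\ref{thick} and $X_{<R_g}\ne X$, then the curves of genus at most $g$ are not Zariski dense in $X^*$.
\end{theorem}

\bproof Let $C\not\subset Z$ be such a curve, so that $\Area(C)\le8\pi g/\kappa$. On its normalization the function $w=\log\sum\|f_i\|^2$ is bounded above, and $dd^cw=\Phi^*\omega_{FS}-2\omega$ off the punctures. As in the proof of (\ref{pay}), the punctures contribute non-negative masses to $dd^cw$. Hence
$$\int_C\Phi^*\omega_{FS}\le2\Area(C).$$
By Theorem~\ref{weight}(2), $\Phi$ is an immersion on $U$. So $\Phi^*{\cal O}(1)$ is big, and some multiple of it is the sum of an ample divisor and an effective divisor $E$. Enlarge $Z$ to contain $\mu(E)$. The strict transforms of our curves then have bounded degree in $Y$, and lie in finitely many algebraic families. The genus is a constructible function in a family, so the union of these curves is a constructible set.

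Suppose that this set is dense. Then it contains a Zariski open set. The complement of $X_{<R_g/2}$ has non-empty interior, so one of the curves passes through a point of it. The ball of radius $R_g/4$ about that point is embedded in $X$. A complex curve is a minimal surface and $D$ has non-positive curvature, so the monotonicity formula gives $\Area(C)\ge\pi(R_g/4)^2$. This is a contradiction if $R_g^2>128g/\kappa$. \qed

\section{Finiteness for congruence lattices.}

We now let the lattice vary.

\begin{theorem}\label{main}
Fix a bounded symmetric domain $D$ and an integer $g_0\ge0$. For all but finitely many conjugacy classes of irreducible congruence lattices $\Gamma\subset\Aut(D)$, there is a proper closed subset $Z\subset X^*$ that satisfies (1), (2) and (3) of Theorem~\ref{thick} and contains every curve of genus at most $g_0$. If $D$ is irreducible of rank at least two, this holds for all but finitely many conjugacy classes of lattices.
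\end{theorem}

We first give an application. For an integral lattice $\Lambda$ of signature $(2,n)$, let $O^+(\Lambda)$ be the group of isometries preserving the associated domain $D$ of type IV.

\begin{corollary}\label{orth}
Up to scaling, there are only finitely many integral lattices $\Lambda$ of signature $(2,n)$, with $n\ge3$ arbitrary, for which $O^+(\Lambda)\backslash D$ is not of general type. For all large $d$, the conclusions of Theorem~\ref{thick} hold for the moduli space of polarized K3 surfaces of degree $2d$.
\end{corollary}

\bproof Ma \cite{Ma} proved that there are only finitely many such $\Lambda$ with $n\ge21$, so we may fix $n$. The K3 moduli spaces are quotients by finite index subgroups of $O^+(\Lambda)$, for pairwise non-similar lattices $\Lambda$ with $n=19$. By Theorem~\ref{main}, it is therefore enough to show that a finite index subgroup of $O^+(\Lambda)$ preserves only finitely many lattices $\Lambda'\subset\Lambda\otimes\R$, up to scaling.

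By Borel density and Burnside's theorem, the subgroup spans a subring of some finite index $m$ in $\End(\Lambda)$. Put $\Lambda''=\End(\Lambda)\Lambda'$. Then $m\Lambda''\subset\Lambda'\subset\Lambda''$. So $\Lambda''$ is a lattice stable under $\End(\Lambda)$, and hence is a real multiple of $\Lambda$. This leaves finitely many choices for $\Lambda'$. \qed

Theorem~\ref{main} follows at once from Theorems~\ref{thick} and~\ref{genus} and the next result. In the higher rank case we also use that all lattices are arithmetic, by Margulis' theorem.

\begin{theorem}\label{BS}
Let $\Gamma_i\subset G$ be pairwise non-conjugate lattices, with quotients $X_i$. Suppose that the $\Gamma_i$ are irreducible congruence lattices, or that $D$ is irreducible of rank at least two. Then $\vol (X_i)_{<R}/\vol X_i\to0$ for every $R$.
\end{theorem}

This property is called Benjamini--Schramm convergence, and we claim no novelty for the method of proof. The use of random subgroups comes from Abert et al.\ \cite{ABB}, and the use of heights from Fr\c{a}czyk, Hurtado and Raimbault \cite{FHR}. For closely related statements and arguments see \cite{Fr}, \cite{Le}, \cite{FH} and \cite{Ra}. We include a proof because we must allow torsion, cusps, varying fields and disconnected $G$ at the same time.

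We use H.-C. Wang's theorem \cite{Wa} that a lattice in $G^0$ lies in only finitely many others. Note also that $\Gamma^+$ determines $\Gamma$ up to finitely many choices, since its normalizer in $G$ is a lattice.

Suppose that the theorem fails. After passing to a subsequence, the ratio is at least some $\delta>0$ for a fixed $R$. The closed subgroups of $G$ form a compact metrizable space in the Chabauty topology. Let $\tau_i$ be the distribution of $g^{-1}\Gamma_ig$, where $g$ is random in $\Gamma_i\backslash G$. We may assume that the $\tau_i$ converge weakly to a probability measure $\tau$, which is invariant under conjugation.

\begin{lemma}\label{limit}
With positive $\tau$-probability, $H^+$ is a Zariski dense subgroup of a non-empty product of factors $G_j$.
\end{lemma}

\bproof Let $O$ be a relatively compact open neighborhood of $1$ containing no non-trivial subgroup, and put $K=\{g:d(0,g0)\le R\}$. A subgroup with a non-trivial element in $K$ meets the compact set $(K\cup\bar O^2)-O$, as one sees by taking the first power of that element outside $O$. Meeting a compact set is a closed condition. So $H\ne1$ with $\tau$-probability at least $\delta$.

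For each $m$, consider the space of polynomials of degree at most $m$ on $\End(\g)$ that vanish on $H$. This defines an equivariant Borel map from subgroups to a union of Grassmannians. By Furstenberg's lemma \cite{Fu}, a $G^0$-invariant probability measure on the projective space of a representation is supported on fixed points. So for almost every $H$ the Zariski closure $\bar H$ is normalized by $G^0$, and $\bar H\cap G^0$ is a product of factors. If $1\ne h\in H$, the commutators of $h$ with $G^0$ lie in this product and are not all trivial. Finally $H^+$ has finite index in $H$, so it is Zariski dense in the product. \qed

{\bf Proof of Theorem~\ref{BS}.} Suppose first that $D$ is irreducible of rank at least two. We may assume that the $\Gamma_i^+$ are pairwise non-conjugate. By \cite{ABB}, the random conjugates of pairwise non-conjugate lattices in a simple adjoint group of higher rank converge to the trivial group. This contradicts Lemma~\ref{limit}.

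Now let the $\Gamma_i$ be irreducible congruence lattices, with fields $k_i$ and $\Q$-groups $\HH_i$. Choose $H$ as in Lemma~\ref{limit} in the support of $\tau$. After conjugating, we may assume that $\Gamma_i\to H$. A Zariski dense subgroup of a non-trivial connected semisimple group in characteristic zero contains a Zariski dense free subgroup of rank two \cite{Ti}. Let $\psi:F_2\to H^+$ be the inclusion of such a subgroup. By approximating its generators we get homomorphisms $\psi_i:F_2\to\Gamma_i^+$ that converge to $\psi$. We proceed in four steps.

\medskip
{\it Step 1. The degrees $[k_i:\Q]$ are bounded.}

The factors $\g_j$ have a common dimension $b$, and the adjoint representation places $\Gamma_i^+$ in $SL_b(k_i)$. A virtually solvable subgroup of $GL_b(\C)$ has a solvable subgroup whose index and derived length are bounded in terms of $b$ \cite{We}. So there is one non-trivial word in $F_2$ that is killed by every representation of dimension $b$ with virtually solvable image. Since $\psi$ is injective, $\psi_i(F_2)$ is not virtually solvable for large $i$.

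For a finite set $\Sigma\subset SL_b(k)$, put
$$\hat h(\Sigma)=\frac1{[k:\Q]}\sum_vn_v\log^+R_v(\Sigma),$$
where $n_v$ is the local degree and $R_v$ the joint spectral radius at the place $v$. Breuillard's height gap theorem \cite{Bre} says that $\hat h(\Sigma)\ge\epsilon(b)>0$ if $\Sigma$ is symmetric, contains $1$, and generates a group that is not virtually solvable.

Let $\Sigma_i$ consist of $1$ and the images under $\psi_i$ of the two generators and their inverses. At finite places and at compact real places $\Sigma_i$ lies in a bounded group, so $R_v=1$. At the remaining $l$ places $R_v$ is bounded, because the $\psi_i$ converge. Hence $\epsilon(b)\le C/[k_i:\Q]$, with $C$ independent of $i$.

\medskip
{\it Step 2. After conjugation, infinitely many $\Gamma_i^+$ contain one Zariski dense subgroup $\Delta$ of $G^0$.}

Fix $x\in F_2$. The trace of $\psi_i(x)\in SL_b(k_i)$ is an algebraic integer. Its conjugates are the traces of $\psi_i(x)$ on the $\g_j$, which converge, together with traces at compact places, which have absolute value at most $b$. By Step 1 these numbers range over a finite set. So for large $i$, the elements $\psi_i(x)$ and $\psi(x)$ have the same trace on each $\g_j$.

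In particular the traces of $\psi(x)$ on the various $\g_j$ are Galois conjugate. For some $x$ one of them differs from $b$, so all of them do. Thus $\psi$ projects non-trivially to every factor. By the choice of $H$, its image is Zariski dense in $G^0$, and so it acts absolutely irreducibly on each $\g_j$.

The character of a representation of $F_2$ of dimension $b$ is determined by its values on a fixed finite set of words \cite{Pr}. So for large $i$ the actions of $\psi$ and $\psi_i$ on $\g_j$ are conjugate by an element of $GL(\g_j)$. By Zariski density this element normalizes $\mathrm{ad}(\g_j)$, and by Schur's lemma it is a scalar times an automorphism of $\g_j$. Hence $\psi_i$ is conjugate to $\psi$ in $\Aut(\g)$. Since $G^0$ has finite index in $\Aut(\g)$, infinitely many of the $\psi_i$ are conjugate to each other under $G^0$. We keep only these indices, renumber, and conjugate so that the $\psi_i$ agree.

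\medskip
{\it Step 3. The group $\Delta$ is Zariski dense in $\HH_i$, and the $\HH_i$ can all be identified.}

Let $\mathfrak m$ be the Lie algebra of the Zariski closure of $\Delta$ in $\HH_i$. It is defined over $\Q$. The real Lie algebra of $\HH_i$ has one simple summand for each real place of $k_i$. The algebra $\mathfrak m_\R$ maps onto the sum $\g$ of the non-compact summands, and so by Galois conjugation it maps onto each single summand.

Call two places equivalent if the corresponding projections of $\mathfrak m_\R$ have the same kernel. This relation is Galois invariant, and equivalent places have isomorphic real summands. A non-compact place is thus equivalent to no compact place. It is equivalent to no other non-compact place, since $\mathfrak m_\R$ maps onto $\g$. The Galois group permutes the places transitively, so all the kernels are distinct. They are maximal ideals with non-abelian simple quotients, and it follows that $\mathfrak m$ is the whole Lie algebra.

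Now take the Zariski closure of $\Delta$ in $\HH_1\times\HH_i$. It maps onto both factors. It is a proper subgroup, because the two projections to $G^0$ agree on $\Delta$. The factors are adjoint and $\Q$-simple, so by Goursat's lemma the closure is the graph of a $\Q$-isomorphism. This isomorphism respects the projections to $G^0$, and we use it to identify every $\HH_i$ with $\HH=\HH_1$.

\medskip
{\it Step 4. The $\Gamma_i^+$ contain a common lattice.}

Let $\tilde\Delta$ be the preimage of $\Delta$ in $\tilde\HH(\Q)$. It lies in an arithmetic group. Its image contains the commutator subgroup of $\Delta$, so it is Zariski dense. The strong approximation theorem of Weisfeiler and Nori \cite{Wei}, \cite{No} says that a Zariski dense subgroup of an arithmetic group, in a simply connected semisimple $\Q$-group, has open closure in the finite adelic points. So the closure $\Omega$ of $\tilde\Delta$ in $\tilde\HH(\mathbb A_f)$ is compact and open.

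The preimage of $\Gamma_i^+$ in $\tilde\HH(\Q)$ is an open subgroup in the adelic topology. It is therefore closed, and so contains $\tilde\HH(\Q)\cap\Omega$. The image of this last group in $G^0$ is a lattice that does not depend on $i$.

\medskip
By Wang's theorem there are only finitely many possibilities for $\Gamma_i^+$, and hence for $\Gamma_i$. This contradiction proves Theorem~\ref{BS}, and with it Theorem~\ref{main}. \qed

{\bf Remarks.} (1) Neither hypothesis in Theorem~\ref{main} can be dropped for all $D$. The group $PSL_2(\Z)$ has infinitely many finite index subgroups of genus zero, and the product of the $j$-line with any modular curve is ruled.

(2) The conclusions pass to subgroups of finite index, with $Z$ replaced by its preimage. Since maximal arithmetic lattices are congruence lattices, the conclusions hold for every irreducible arithmetic lattice in $\Aut(D)$ outside finitely many commensurability classes, taken up to conjugacy.

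(3) The constants $R$ and $\delta$ depend on $D$. We do not know whether the number of exceptions remains finite when all dimensions are taken together.

\end{document}
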